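\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examp}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Runge approximation for complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Stein manifold of dimension $n$, with an arbitrary Hermitian metric
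$\omega$ and a smooth real $(1,1)$-form $\chi$, and let $2\le m\le n$. We prove that
the equation $(\chi+dd^cu)^m\wedge\omega^{n-m}=f\omega^n$ has a smooth admissible
solution on $X$ for every smooth $f>0$, with no condition at infinity. Moreover,
every smooth admissible solution near a holomorphically convex compact set is a limit
of global ones. The method also applies to the $J$-equation, to other quotient
equations and, on pseudoconvex domains in $\C^n$, to the supercritical deformed
Hermitian Yang--Mills equation.
\end{abstract}
\maketitle

\section{Introduction}
The existence theory of complex Hessian equations has been developed mainly on compact
spaces. The Dirichlet problem in $\C^n$ was solved by Li \cite{Li04}, and in the weak
sense by B\l ocki \cite{Bl05}. Closed K\"ahler manifolds were treated by Dinew and
Ko\l odziej \cite{DK17}, closed Hermitian manifolds by Sz\'ekelyhidi \cite{Sz18} and
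Zhang \cite{Zh17}, and compact Hermitian manifolds with boundary by Collins and Picard
\cite{CP22}.

In the viscosity approach of Lu \cite{Lu13}, a solution is obtained from a subsolution
and a supersolution lying above it. On a Stein manifold subsolutions exist for any
right-hand side, but there is no obvious supersolution above them. The solutions of
Dirichlet problems on an exhaustion may therefore tend to $+\infty$. For linear
elliptic equations this difficulty is overcome by the Runge theorem of Lax \cite{La56}
and Malgrange \cite{Ma56}, whose proof is by duality.

For nonlinear equations a Runge theorem can be false. Every entire convex solution of
$\det D^2u=1$ is a quadratic polynomial, by the theorem of J\"orgens, Calabi and
Pogorelov. So is every entire solution of the real supercritical special Lagrangian
equation \cite{Yu06}. In the complex case there are Liouville theorems under growth
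conditions \cite{DK17,FMW26,HS26}. There are also non-quadratic entire solutions with
constant right-hand side, found by explicit constructions \cite{Wa16,WW26}.

We show that complex Hessian equations have the Runge property on every Stein manifold.
Let $(X,\omega)$ be a Hermitian manifold of dimension $n\ge2$, let $\chi$ be a smooth
real $(1,1)$-form, and let $f$ be a smooth positive function. Neither $\omega$ nor
$\chi$ is assumed to be closed. With $dd^c=i\partial\bar\partial$ and $2\le m\le n$,
consider
\begin{equation}\label{eq: hessian}
(\chi+dd^cu)^m\wedge\omega^{n-m}=f\,\omega^n .
\end{equation}
A solution is \emph{admissible} if $(\chi+dd^cu)^j\wedge\omega^{n-j}>0$ for
$1\le j\le m$.

\medskip
\noindent{\bf Theorem A.} {\it Assume that $X$ is Stein. Let $K\subset X$ be a
holomorphically convex compact set and $u$ a smooth admissible solution of
\eqref{eq: hessian} near $K$. Then there are smooth admissible solutions of
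\eqref{eq: hessian} on $X$ which converge to $u$, with all derivatives, on a
neighborhood of $K$.}

\medskip
\noindent{\bf Theorem B.} {\it If $X$ is Stein, then \eqref{eq: hessian} has a smooth
admissible solution on $X$, for all $\omega$, $\chi$ and $f$.}

\medskip
For $1<m<n$ we know of no earlier result of either kind, even in $\C^n$ with its
standard K\"ahler form $\beta$. In that case a single entire solution approximates all
the local ones.

\medskip
\noindent{\bf Corollary C.} {\it There is a smooth admissible solution $u$ of
$(dd^cu)^m\wedge\beta^{n-m}=\beta^n$ on $\C^n$ with the following property. Every
smooth admissible solution near a polynomially convex compact set $K$ is a limit of
translates of $u$, with all derivatives, on a neighborhood of $K$.}

\medskip
The proof uses little of the structure of \eqref{eq: hessian}. Let $\Cc$ be a subset of
the bundle of real $(1,1)$-forms on $X$. For a complex subspace $E\subset T_zX$, let
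$\Cc|_E$ be the set of restrictions to $E$ of the forms in $\Cc_z$, and let $\tr_E$ be
the trace on $E$ with respect to $\omega$. We consider the following conditions.

\smallskip
\noindent(H1) $\Cc$ is open, its fibers are convex, and it is stable under addition of
semipositive forms.

\noindent(H2) There are an integer $1\le d\le n-1$ and a smooth real $(1,1)$-form
$\alpha$ such that $\Cc|_E=\{T:\tr_E(\alpha+T)>0\}$ for every complex $d$-plane $E$.

\noindent(H3) The function $\Fc(z,T)=\sup\{t\in\R: T-t\omega\in\Cc_z\}$ is smooth, and
its derivative in $T$ is positive definite.

\noindent(H4) If $D\Subset X$ is a smoothly bounded domain and $V\in C^\infty(\ol D)$
satisfies $dd^cV\in\Cc$ on $\ol D$, there is $u\in C^\infty(\ol D)$ with
$\Fc(z,dd^cu)=0$ in $D$ and $u=V$ on $\partial D$.

\medskip
\noindent{\bf Theorem D.} {\it Assume that $X$ is Stein and that {\rm(H1)--(H4)} hold.
Then the conclusions of Theorems A and B hold for smooth solutions of
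$\Fc(z,dd^cu)=0$.}

\medskip
Equation \eqref{eq: hessian} satisfies these conditions with $d=n-m+1$. The
$J$-equation and the supercritical deformed Hermitian Yang--Mills equation correspond to
$d=1$; see Examples \ref{ex: quotient} and \ref{ex: phase}.

The main step is local (Proposition \ref{prop: main}). Given a strict subsolution $v$,
we modify it on one side of a real hyperplane. The new subsolution $V$ has the property
that any subsolution with the boundary values of $V$ is at most $v+\e$ on a separating
set close to the hyperplane. This replaces the missing supersolution. The bound comes
from the maximum principle on the level sets of a holomorphic function. These level sets
follow a paraboloid and leave it through many thin parallel tubes. In the tubes we meet
the same problem in dimension $n-1$. In dimension $d+1$ the problem in the tubes is
linear, by (H2), and we solve it by duality.

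Adding a large form of rank one to pass to a cone in lower dimension is a device of
Trudinger \cite{Tr95} and Sz\'ekelyhidi \cite{Sz18}. Restrictions of subsolutions to
submanifolds were studied by Harvey and Lawson \cite{HL14}. The passage from local to
global is a variant of Grauert's bumping method \cite{Gr58}.

\medskip
\noindent{\bf Remark.} We obtain no control of the solutions at infinity. A general
right-hand side $F(z,u)$ as in \cite{Lu13} cannot be allowed: an admissible solution of
$(dd^cu)^m\wedge\beta^{n-m}=e^u\beta^n$ satisfies $\Delta u\ge ce^{u/m}$ with $c>0$, so
it cannot be entire \cite{Os57}. For $m<n$ we do not know whether the Stein hypothesis
can be weakened to the existence of a strictly $m$-subharmonic exhaustion.

\section{Preliminaries}
In Sections 2--4 we assume only (H1) and (H2). A \emph{strict subsolution} on a set $Q$
is a function $v$, smooth near $Q$, such that $dd^cv\in\Cc$ on $Q$. The restriction of
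$\Cc$ to a complex submanifold of dimension greater than $d$ again satisfies (H1) and
(H2), with the same $d$. Strict subsolutions restrict to strict subsolutions.

\subsection{Forms of rank one}
\begin{lemma}\label{lem: rank one}
Let $\mathcal K$ be a compact set of triples $(z,T,\xi)$, where $T$ is a real
$(1,1)$-form and $\xi\neq0$ is a $(1,0)$-covector at $z$. Assume that
$T|_{\ker\xi}\in\Cc|_{\ker\xi}$ on $\mathcal K$. Then there is $t_0$ such that
$T+t\,i\xi\wedge\bar\xi\in\Cc$ for all $t\ge t_0$ and all triples in a neighborhood of
$\mathcal K$.
\end{lemma}
\begin{proof}
Fix a triple in $\mathcal K$. Choose $T'\in\Cc_z$ equal to $T$ on $\ker\xi$, and $c>0$
with $T'-c\omega\in\Cc_z$. The form $T-T'+c\omega$ is positive definite on $\ker\xi$, so
it becomes positive definite after adding $t\,i\xi\wedge\bar\xi$ with $t$ large. Hence
$T+t\,i\xi\wedge\bar\xi\in\Cc_z$. By (H1) this remains true for nearby triples and
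larger $t$. We conclude by compactness.
\end{proof}

\subsection{Gluing subsolutions}
For $c>0$ let $M_c(a,b)$ be a regularized maximum. It is smooth, convex and
non-decreasing in each variable, and $M_c(a+t,b+t)=M_c(a,b)+t$. It lies between
$\max(a,b)$ and $\max(a,b)+c$, and equals $\max(a,b)$ if $|a-b|\ge c$. At each point,
$dd^cM_c(v_1,v_2)$ dominates a convex combination of $dd^cv_1$ and $dd^cv_2$. Thus $M_c$
preserves strict subsolutions.

\begin{lemma}\label{lem: completion}
Let $v$ be a strict subsolution on a compact set $Q$, let $F$ be holomorphic near $Q$,
and let $R>0$. If $V_1$ is a strict subsolution on $Q\cap\{|F|\le3R\}$, there is a
strict subsolution $V$ on $Q$ equal to $V_1$ near $Q\cap\{|F|\le R\}$.
\end{lemma}
\begin{proof}
The function $V_2=v+N(|F|^2-4R^2)$ is a strict subsolution for $N\ge0$. For $N$ large we
have $V_2<V_1-1$ where $|F|\le R$, and $V_2>V_1+1$ where $5R/2\le|F|\le3R$. Take
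$V=M_1(V_1,V_2)$ where $|F|<3R$, and $V=V_2$ where $|F|>5R/2$.
\end{proof}

\subsection{A sequence of entire functions}
From here to the end of Section 4, the data $\Cc,\omega,\alpha$ are defined on an open
set $\Omega\subset\C^n$, and $Q\subset\Omega$ is compact. We write $x=\re z_1$ and
$E_0=\ker dz_2$. For $s_0\in\R$ and $\delta>0$ put
\begin{equation}\label{eq: rho}
\rho(z)=\rho(z_1,z_2)=x-s_0+\delta|z_2|^2 .
\end{equation}
Let $\sigma$ be the Weierstrass sigma function of the lattice $\Z+i\Z$. Its zeros are
the lattice points, $\sigma'(0)=1$, and
\begin{equation}\label{eq: sigma}
\sigma(\zeta+p)=\pm\sigma(\zeta)e^{\pi\bar p(\zeta+p/2)},\qquad p\in\Z+i\Z .
\end{equation}
For a large integer $k$ put $\lambda=(2k\delta/\pi)^{1/2}$. The function
\emph{associated with} $\rho$ is
$$
F_k(z)=e^{k(z_1-s_0)}\sigma(\lambda z_2).
$$
For $a\in\lambda^{-1}(\Z+i\Z)$ let $D_a\subset\C$ be the open disc with center $a$ and
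radius $k^{-2}$. For $k$ large these discs have disjoint closures.

\begin{lemma}\label{lem: tubes}
{\rm(i)} $F_k\to0$ with all derivatives, locally uniformly in $\{\rho<0\}$.

Fix $\theta,R>0$. Then the following hold for all large $k$.

{\rm(ii)} If $z\in Q$, $\rho(z)\ge\theta$ and $|F_k(z)|\le R$, then $z_2$ lies in one of
the discs $D_a$, and
$$
|\partial F_k/\partial z_2|\ge e^{k\theta},\qquad|\partial F_k/\partial z_1|\le kR .
$$

{\rm(iii)} Let $D_a$ meet $z_2(Q)$ and let $|c|\le R$. If $\rho(z_1,a)>\theta$, the
equation $F_k(z_1,z_2)=c$ has exactly one solution $z_2=\gamma(z_1)$ in $D_a$. The
function $\gamma$ is holomorphic and $|\gamma'|\le1/k$.
\end{lemma}
\begin{proof}
Write $\lambda z_2=p+\zeta$, where $p$ is a nearest lattice point. By \eqref{eq: sigma},
\begin{align*}
|F_k|&=e^{k\rho}e^{-\pi|\zeta|^2/2}|\sigma(\zeta)|,\\
|\partial F_k/\partial z_2|&=\lambda e^{k\rho}e^{-\pi|\zeta|^2/2}
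|\sigma'(\zeta)+\pi\bar p\,\sigma(\zeta)| .
\end{align*}
Thus $|F_k|$ is comparable to $e^{k\rho}|\zeta|$, with absolute constants. This gives
(i). In (ii) we get $|\zeta|=O(e^{-k\theta})$, while $|p|=O(\sqrt k)$ and
$\partial F_k/\partial z_1=kF_k$. The assertions follow.

For (iii), let $\rho(z_1,a)>\theta/2$. On $\partial D_a$ we have $\rho\ge\theta/4$ and
$|\zeta|=\lambda k^{-2}$, hence $|F_k|>R$. Since $F_k(z_1,\cdot)$ has exactly one zero
in $D_a$, and it is simple, Rouch\'e's theorem gives the holomorphic function $\gamma$.
Cauchy's estimate gives $|\gamma'|\le2\theta^{-1}k^{-2}$ where $\rho(z_1,a)>\theta$.
\end{proof}

\subsection{An approximate Cauchy problem}
The next lemma is proved by the duality argument of \cite{La56,Ma56}. We use Aronszajn's
theorem \cite{Ar57}: a solution of a linear second order elliptic equation with smooth
real coefficients on a connected open set is zero if it vanishes on a non-empty open
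subset.

\begin{lemma}\label{lem: Cauchy}
For every $h\in C^\infty(\Omega)$ and $\eta>0$ there is $\phi\in C^\infty(\C^n)$ such
that
$$
|h+\tr_{E_0}dd^c(\rho^2\phi)|<\eta\quad\text{on }Q\cap\{\rho\ge0\}.
$$
\end{lemma}
\begin{proof}
Fix $b\in\C$. On $Y=\Omega\cap\{z_2=b\}$ the operator $P=\tr_{E_0}dd^c$ is elliptic. Put
$L=Q\cap Y\cap\{\rho\ge0\}$. We claim that the functions $P(\rho^2\phi)$, with $\phi$
smooth and independent of $z_2$, are dense in $C(L)$.

Let $\mu$ be a signed measure on $L$ which annihilates them. Then $P^*\mu=0$ on
$Y^+=Y\cap\{\rho>0\}$, so $\mu$ is smooth there. Every component of $Y^+$ contains a
point outside $Q$, as one sees by increasing $x$. By Aronszajn's theorem $\mu=0$ on
$Y^+$. Thus $\mu$ is carried by $\{\rho=0\}$. There $P(\rho^2\phi)$ is the product of
$\phi$ and a fixed positive function, so $\mu=0$. The claim follows from the
Hahn--Banach theorem.

We get a function $\phi_b$ which satisfies the required inequality on $L$. By
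compactness it does so at all points of $Q\cap\{\rho\ge0\}$ with $z_2$ near $b$. Since
$\tr_{E_0}dd^c$ commutes with multiplication by functions of $z_2$, we can patch
finitely many $\phi_b$ with a partition of unity in $z_2$.
\end{proof}

\section{A comparison principle along hypersurfaces}
In the induction we restrict functions to hypersurfaces which are only close to
hyperplanes. We therefore need a class of functions that tolerates small changes of the
metric. Below, $\|T\|$ is the operator norm of a form with respect to $\omega$.

\begin{definition}
Let $0<\kappa\le1$. A real $(1,1)$-form $T$ at a point is \emph{$\kappa$-admissible} if
for every complex $d$-plane $E$,
\begin{equation}\label{eq: admissible}
\tr_E(\alpha+T)+\kappa\big(1+\|T|_E\|\big)\ge0 .
\end{equation}
\end{definition}

By (H2), every form in $\ol\Cc$ is $\kappa$-admissible. The left-hand side of
\eqref{eq: admissible} is non-decreasing in $T|_E$, because the trace of a semipositive
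form is at least its norm.

\begin{definition}
Let $s\in\R$ and let $V$ be smooth near $Q$. A \emph{$\kappa$-competitor} for $(Q,s,V)$
is an upper semicontinuous function $u:Q\cap\{x>s\}\to[-\infty,+\infty)$ with the
following property. If $u(z)>V(z)$, then $z$ is an interior point of $Q$, the function
$u$ is $C^2$ near $z$, and $dd^cu(z)$ is $\kappa$-admissible.
\end{definition}

\begin{lemma}\label{lem: comparison}
Let $\Sigma$ be a locally closed smooth complex hypersurface. Let
$Y\subset\Sigma\cap Q\cap\{x>s\}$ be compact, and let $Y'\subset Y$ be such that
$Y\setminus Y'$ is open in $\Sigma\cap Q$. Let $q$ be smooth near $Y$. Assume that at
each point of $Y$ some $d$-plane $E$ tangent to $\Sigma$ satisfies
\begin{equation}\label{eq: barrier}
\tr_E(\alpha+dd^cq)+\kappa(1+\|dd^cq\|)<0 .
\end{equation}
Then every $\kappa$-competitor $u$ satisfies
$$
\sup_Y(u-q)\le\max\Big\{\sup_Y(V-q),\ \sup_{Y'}(u-q)\Big\}.
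$$
\end{lemma}
\begin{proof}
Otherwise the maximum of $u-q$ on $Y$ is attained at a point of $Y\setminus Y'$ where
$u>V$. This point is interior to $Q$, so it is a local maximum on $\Sigma$. There
$dd^cu\le dd^cq$ on the tangent space of $\Sigma$, and \eqref{eq: admissible}
contradicts \eqref{eq: barrier}.
\end{proof}

\section{The local construction}
\begin{prop}\label{prop: main}
Let $v$ be a strict subsolution on $Q$, let $s\in\R$ and $\e>0$. There are a strict
subsolution $V$ on $Q$, a relatively open set $U\subset Q$ and $\kappa\in(0,1]$ such
that:

{\rm(a)} $Q\cap\{x\le s\}\subset U$ and $\ol U\subset\{x<s+\e\}$;

{\rm(b)} $V=v$ where $x\le s$, and $|V-v|\le\e$ on $\ol U$;

{\rm(c)} every $\kappa$-competitor $u$ for $(Q,s,V)$ satisfies $u\le v+\e$ on
$\ol U\setminus U$.
\end{prop}

We argue by induction on $n\ge d+1$. We may assume that $\e<1$ and, after shrinking
$\Omega$, that $v$ is a strict subsolution on $\Omega$. It is enough to prove (b) and
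(c) with $7\e$ in place of $\e$.

Define $\rho$ by \eqref{eq: rho}, with $s_0=s+\e/2$ and with $\delta$ so small that
$\delta|z_2|^2<\e/4$ on $Q$. We will choose a number $0<\theta<\e/50$. On and near $Q$
we then have
\begin{equation}\label{eq: position}
x\le s\ \Longrightarrow\ \rho<-6\theta,\qquad\quad
\rho\le6\theta\ \Longrightarrow\ x<s+\e .
\end{equation}
In both cases below, $k$ is taken large after all the other constants have been fixed.

\subsection{The case $n=d+1$}
Here the $d$-planes are the hyperplanes. Put $H=\ker\partial\rho$ and
$S=Q\cap\{\rho=0\}$.

\medskip
\noindent{\bf Step 1: A function $w$ with almost vanishing traces.}
Since $H\neq E_0$, the function $\ell=\tr_H(i\,dz_2\wedge d\bar z_2)$ is positive, and
$\tr_Hdd^c\rho=\delta\ell$. Choose $A>0$ so large that
$$
B:=\frac{A^2\ell-\tr_H(\alpha+dd^cv)}{\delta\ell}>0\quad\text{on }Q,
$$
and put $g=Az_2$. Choose $c_0>0$ and $0<\eta<1$ such that, on $Q$,
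$$
\tr_{E_0}(i\partial\rho\wedge\bar\partial\rho)\ge2c_0,\qquad
\eta\,(3|\rho|+\rho^2)\le\e .
$$
By Lemma \ref{lem: Cauchy} there is a smooth $\phi$ such that
$$
w=v-|g|^2+B\rho+\rho^2\phi
$$
satisfies
\begin{equation}\label{eq: tube trace}
|\tr_{E_0}(\alpha+dd^cw)|<c_0\eta\quad\text{on }Q\cap\{\rho\ge0\}.
\end{equation}
On $S$, the restriction of $dd^c(B\rho+\rho^2\phi)$ to $H$ is that of $B\,dd^c\rho$. By
the definition of $B$ we get
\begin{equation}\label{eq: wall trace}
\tr_H(\alpha+dd^cw\pm\eta\,dd^c\rho)=\pm\eta\delta\ell\quad\text{on }S .
\end{equation}

\medskip
\noindent{\bf Step 2: A small correction $\psi$.}
For $N\ge1$ put $\Theta=\eta\,dd^c\rho+N\,i\partial\rho\wedge\bar\partial\rho$. If $N$
is large, then at every point of $S$,
\begin{equation}\label{eq: collar 0}
dd^cw+\Theta\in\Cc,\qquad\tr_E(\alpha+dd^cw-\Theta)<0\ \text{ for all hyperplanes }E .
\end{equation}
The first assertion follows from \eqref{eq: wall trace}, (H2) and Lemma
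\ref{lem: rank one}. The second follows from \eqref{eq: wall trace} when $E$ is near
$H$. For the other hyperplanes, $\tr_E(i\partial\rho\wedge\bar\partial\rho)$ has a
positive lower bound.

Fix such an $N$. Choose $\theta$ so small that $5N\theta\le\eta$ and that, on
$Q\cap\{|\rho|\le5\theta\}$, we have \eqref{eq: collar 0} and
\begin{equation}\label{eq: close}
B+\rho\phi>0,\qquad\big|w+|g|^2-v\big|\le\e .
\end{equation}
Let $p$ be a smooth function on $\R$ with $p(0)=0$, $p'(0)=2\eta$ and
$\eta\le p''\le N$, such that $p''=N$ on $[-4\theta,4\theta]$ and $p''=\eta$ outside
$[-5\theta,5\theta]$. Then $p'\ge\eta$ on $[-4\theta,4\theta]$, and
$|p(t)|\le\eta(3|t|+t^2)$. Put $\psi=p\circ\rho$. Then $|\psi|\le\e$ on $Q$, and
$dd^c\psi\ge\Theta$ where $|\rho|\le4\theta$. Hence on $Q\cap\{|\rho|\le4\theta\}$, for
all hyperplanes $E$,
\begin{equation}\label{eq: collar}
dd^c(w+\psi)\in\Cc,\qquad\tr_E\big(\alpha+dd^c(w-\psi)\big)<0 .
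\end{equation}
Since $\tr_{E_0}dd^c\psi\ge2c_0\eta$, \eqref{eq: tube trace} gives, on
$Q\cap\{\rho\ge0\}$,
\begin{equation}\label{eq: tube}
\tr_{E_0}\big(\alpha+dd^c(w+\psi)\big)>0>\tr_{E_0}\big(\alpha+dd^c(w-\psi)\big).
\end{equation}

\medskip
\noindent{\bf Step 3: Definition of $V$ and $U$.}
Let $F=F_k$ be associated with $\rho-2\theta$. Thus $F\to0$ uniformly on
$Q\cap\{\rho\le\theta\}$. Put
$$
G=g+F,\qquad R=2\max_Q|g|+1,\qquad V_0=w+\psi+|G|^2 .
$$
By Lemma \ref{lem: tubes}(ii), uniformly on $Q\cap\{\rho\ge3\theta,\ |F|\le3R\}$,
\begin{equation}\label{eq: dG}
|\partial G/\partial z_2|\to\infty,\qquad
\frac{dG}{\partial G/\partial z_2}\to dz_2\qquad(k\to\infty).
\end{equation}
By \eqref{eq: tube}, (H2) and Lemma \ref{lem: rank one}, $V_0$ is a strict subsolution
on this set for $k$ large. It is also a strict subsolution on
$Q\cap\{|\rho|\le4\theta\}$, by \eqref{eq: collar} and because $|G|^2$ is
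plurisubharmonic.

On $Q\cap\{|\rho|\le\theta\}$ the difference $V_0-v$ converges uniformly to
$\rho(B+\rho\phi)+p(\rho)$. So for $k$ large we have $\pm(V_0-v)>\eta\theta/4$ where
$\theta/2\le\pm\rho\le\theta$. Therefore
$$
V_1=\begin{cases}
v&\text{where }\rho<-\theta/2,\\
M_{\eta\theta/4}(v,V_0)&\text{where }|\rho|<\theta,\\
V_0&\text{where }\rho>\theta/2
\end{cases}
$$
is a well defined strict subsolution on $Q\cap\{|F|\le3R\}$. Let $V$ be given by Lemma
\ref{lem: completion}.

Fix $0<r<1$ with $rR\le\e$. Then $\big||G|^2-|g|^2\big|\le\e$ on $Q\cap\{|F|\le r\}$.
With \eqref{eq: close} this gives
\begin{equation}\label{eq: V close}
|V-v|\le4\e\quad\text{on }Q\cap\{|F|\le r,\ \rho\le5\theta\}.
\end{equation}
Put $U=Q\cap\{|F|<r,\ \rho<4\theta\}$. Then (a) and (b) follow from
\eqref{eq: position} and \eqref{eq: V close}.

\medskip
\noindent{\bf Step 4: The remaining constants.}
Choose $C$ so large that, on $Q$, the form $\alpha-C\,dd^c|z|^2$ has negative trace on
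every hyperplane, and $\alpha+dd^c(v-C|z_2|^2)$ has negative trace on $\ker dz_1$. By
\eqref{eq: collar}, \eqref{eq: tube} and compactness, there is $\kappa\in(0,1]$ such
that \eqref{eq: barrier} holds on $Q$ in each of the following cases:
\begin{itemize}
\item $q=-C|z|^2$ and $E$ is arbitrary;
\item $q=v-C|z_2|^2$ and $E=\ker dz_1$;
\item $q=w-\psi$, $|\rho|\le4\theta$ and $E$ is arbitrary;
\item $q=w-\psi$, $\rho\ge0$ and $E$ lies in a fixed neighborhood of $E_0$.
\end{itemize}
Adding a pluriharmonic function to $q$ does not affect \eqref{eq: barrier}. Put
$$
M=\max_Q(w+\psi)+4R^2+C\max_Q|z|^2 .
$$
Choose $\nu>0$, and then $0<r'<r$, such that
$$
\nu\log(R/r)\le\e,\qquad\nu\log(R/r')\ge M+\max_Q|w-\psi| .
$$
None of these constants depends on $k$. For $k$ large, the set $Q\cap\{|F|\ge r'\}$ is
contained in $\{\rho>\theta\}$. Note also that
$\partial F/\partial z_1=\partial G/\partial z_1=kF$, so the level sets of $F$ and $G$
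are smooth where $F\ne0$.

\medskip
\noindent{\bf Step 5: Proof of (c).}
Let $u$ be a $\kappa$-competitor. For $|c|=r'$, apply Lemma \ref{lem: comparison} with
$Y=Q\cap\{F=c\}$, $Y'=\emptyset$ and $q=-C|z|^2$. Since $V=V_0$ on $Y$, we get
\begin{equation}\label{eq: rough}
u\le M\quad\text{on }Q\cap\{|F|=r'\}.
\end{equation}

Now let $z^0\in Q$ with $|F(z^0)|=r$, and put $c=G(z^0)$. Take
$$
Y=Q\cap\{G=c,\ |F|\ge r'\},\qquad Y'=Y\cap\{|F|=r'\},
$$
and $q=w-\psi+\nu\log(R/|F|)$. On $Y$ we have $\rho>\theta$ and $|F|=|c-g|\le R$. By
\eqref{eq: dG}, the tangent space of $\{G=c\}$ is close to $E_0$ at the points of $Y$
where $\rho\ge3\theta$. So Lemma \ref{lem: comparison} applies. On $Y$ we have
$V=w+\psi+|c|^2$, hence $V-q\le|c|^2+2\e$. On $Y'$ we have $u-q\le0$, by
\eqref{eq: rough}. Therefore
$$
u(z^0)\le q(z^0)+|c|^2+2\e\le w(z^0)+|g(z^0)|^2+5\e .
$$
By \eqref{eq: close} we obtain
\begin{equation}\label{eq: lateral}
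u\le v+6\e\quad\text{on }Q\cap\{|F|=r,\ \rho\le5\theta\}.
\end{equation}

It remains to treat a point $z^0\in Q$ with $\rho(z^0)=4\theta$ and $|F(z^0)|\le r$. Let
$D_a$ be the disc containing $z^0_2$. Take
$$
Y=Q\cap\{z_1=z_1^0,\ z_2\in\ol{D_a},\ |F|\le r\},\qquad Y'=Y\cap\{|F|=r\},
$$
and $q=v-C|z_2-a|^2$. For $k$ large we have $3\theta\le\rho\le5\theta$ on $Y$. By Lemma
\ref{lem: tubes}(ii), no point of $Y$ has $z_2\in\partial D_a$. Lemma
\ref{lem: comparison}, \eqref{eq: V close} and \eqref{eq: lateral} give
$$
u(z^0)\le v(z^0)+6\e+Ck^{-4}\le v(z^0)+7\e .
$$
This proves the proposition when $n=d+1$.

\subsection{The induction step}
Let $n\ge d+2$, and assume that the proposition holds in dimension $n-1$.

\medskip
\noindent{\bf Step 1: A barrier near $\{\rho=0\}$.}
Where $|\rho|\le1/4$ we have
$$
dd^c(\rho+\rho^2)\ge\tfrac{\delta}{2}\,i\,dz_2\wedge d\bar z_2
+2\,i\partial\rho\wedge\bar\partial\rho .
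$$
The right-hand side is semipositive of rank two, so it vanishes on no hyperplane. By
compactness, every hyperplane at a point of $Q$ contains a $d$-plane on which its trace
is at least a fixed positive constant. Hence there are $A>0$ and $\kappa_0\in(0,1]$ such
that
$$
q=v-A(\rho+\rho^2)
$$
has the following property: at every point of $Q\cap\{|\rho|\le1/4\}$, every hyperplane
contains a $d$-plane satisfying \eqref{eq: barrier} with $\kappa=\kappa_0$. We choose
$\theta$ with $12A\theta\le\e$.

\medskip
\noindent{\bf Step 2: The induction hypothesis on the slices.}
Put $\pi(z)=(z_1,z_3,\dots,z_n)$. For $b\in z_2(Q)$, identify the hyperplane $\{z_2=b\}$
with $\C^{n-1}$ by $\pi$, and restrict $\Cc,\omega,\alpha$ to the slice
$\Omega\cap\{z_2=b\}$. Let $v_b$ be the restriction of $v$, and let $Q_b$ be a compact
neighborhood of $Q\cap\{z_2=b\}$ in this slice. Apply the induction hypothesis to $v_b$
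and $Q_b$, with
$$
s_b=s_0-\delta|b|^2+4\theta
$$
in place of $s$ and $\theta$ in place of $\e$. We get $V_b=v_b+\phi_b$, $U_b$ and
$\kappa_b$.

If $\gamma$ is a holomorphic function of $z_1$, put
$$
\iota_\gamma(z_1,z_3,\dots,z_n)=(z_1,\gamma(z_1),z_3,\dots,z_n).
$$
Consider a point of $Q_b$ which $\iota_\gamma$ maps into $Q$, and at which
$|\gamma-b|+|\gamma'|\le t$. There $\iota_\gamma^*\omega$ and $\iota_\gamma^*\alpha$
differ by $O(t)$ from the forms on the slice. Using one pair in place of the other
changes the left-hand side of \eqref{eq: admissible} by $O(t)(1+\|T|_E\|)$. Hence there
is $t_b\in(0,1]$ such that, at such points with $t=t_b$,
\begin{equation}\label{eq: pullback}
T\text{ is $t_b$-admissible}\ \Longrightarrow\
\iota_\gamma^*T\text{ is $\kappa_b$-admissible on the slice.}
\end{equation}

Choose an open disc $N_b$ with center $b$ and radius at most $t_b/2$, so small that
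\begin{equation}\label{eq: Nb}
\delta\big||z_2|^2-|b|^2\big|<\theta\quad\text{on }\ol{N_b},
\end{equation}
and that the following hold at all $z\in Q$ with $z_2\in\ol{N_b}$:
\begin{gather}
\pi(z)\text{ is interior to }Q_b,\qquad|v(z)-v_b(\pi(z))|\le\e,\label{eq: slice 1}\\
dd^c(v+\phi_b\circ\pi)|_{E_0}\in\Cc|_{E_0}.\label{eq: slice 2}
\end{gather}
Cover $z_2(Q)$ by finitely many of the discs $N_b$. Let $\kappa$ be the minimum of
$\kappa_0$ and the corresponding $t_b$.

\medskip
\noindent{\bf Step 3: Definition of $V$ and $U$.}
Let $F=F_k$ be associated with $\rho$. For $k$ large, each disc $D_a$ which meets
$z_2(Q)$ is contained in one of the chosen discs. Select one and call it $N_{b(a)}$.
Near $\Pi=Q\cap\{|F|\le3\}$ define
$$
W=\begin{cases}
v&\text{where }\rho<3\theta,\\
v+\phi_{b(a)}\circ\pi&\text{where }\rho>\theta\text{ and }z_2\in D_a .
\end{cases}
$$
These cases cover $\Pi$, by Lemma \ref{lem: tubes}(ii). By \eqref{eq: Nb}, for
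$z_2\in N_b$ we have
\begin{equation}\label{eq: levels}
\rho\le3\theta\ \Longrightarrow\ x<s_b,\qquad\quad
x<s_b+\theta\ \Longrightarrow\ \rho<6\theta .
\end{equation}
Since $\phi_b=0$ where $x\le s_b$, the two definitions agree where both apply.

Let $\tau$ be a smooth function on $\R$ with values in $[0,1]$, equal to $0$ on
$(-\infty,-2\theta]$ and to $1$ on $[-\theta,+\infty)$. Put
$$
V_1=W+\e\,\tau(\rho)|F|^2 .
$$
For $k$ large this is a strict subsolution on $\Pi$. Indeed, where $\rho\le-\theta$ it
tends to $v$ in $C^2$. Where $|\rho|\le\theta$ it is the sum of $v$ and a
plurisubharmonic function. Where $\rho>\theta$ we use \eqref{eq: slice 2}, Lemma
\ref{lem: tubes}(ii) and Lemma \ref{lem: rank one}; only finitely many $\phi_b$ occur,
and they do not depend on $k$. Let $V$ be given by Lemma \ref{lem: completion} with
$R=1$.

Consider the relatively open subset of $\Pi$
$$
O=\Pi\cap\Big(\{\rho<3\theta\}\cup
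\bigcup_a\{\rho>\theta,\ z_2\in D_a,\ \pi(z)\in U_{b(a)}\}\Big),
$$
and put $U=O\cap\{|F|<1\}$ and $Z=(\ol O\setminus O)\cap\{|F|\le1\}$. Then $U$ is
relatively open in $Q$, and
\begin{equation}\label{eq: boundary}
\ol U\setminus U\subset Z\cup\big(\ol O\cap\{|F|=1\}\big).
\end{equation}
By \eqref{eq: levels} and properties (a), (b) on the slices, we have $\rho\le6\theta$
and $|W-v|\le\theta$ on $\ol O$. Hence
\begin{equation}\label{eq: V close 2}
|V-v|\le2\e\quad\text{on }\ol O\cap\{|F|\le1\}.
\end{equation}
Together with \eqref{eq: position} and Lemma \ref{lem: tubes}(i), this gives (a) and
(b).

\medskip
\noindent{\bf Step 4: Proof of (c).}
Let $u$ be a $\kappa$-competitor. First let $z^0\in Z$. Then $\rho(z^0)\ge3\theta$, the
coordinate $z_2^0$ lies in a disc $D_a$, and $\pi(z^0)\in\ol{U_b}\setminus U_b$ for
$b=b(a)$. Let $\gamma$ be given by Lemma \ref{lem: tubes}(iii) for $c=F(z^0)$. By
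\eqref{eq: levels} it is defined on $\{x>s_b\}$. We have $\iota_\gamma(\pi(z^0))=z^0$,
and $|\gamma-b|+|\gamma'|\le t_b$ for $k$ large. On $Q_b\cap\{x>s_b\}$ define the upper
semicontinuous function
$$
\tilde u=\begin{cases}
u\circ\iota_\gamma-2\e&\text{on }\iota_\gamma^{-1}(Q),\\
-\infty&\text{elsewhere.}
\end{cases}
$$
On $\iota_\gamma^{-1}(Q)\cap\{x>s_b\}$, \eqref{eq: slice 1} gives
$$
V\circ\iota_\gamma=v\circ\iota_\gamma+\phi_b+\e|c|^2\le V_b+2\e .
$$
So $\tilde u>V_b$ at a point implies $u>V$ at its image. By \eqref{eq: pullback} and
\eqref{eq: slice 1}, $\tilde u$ is a $\kappa_b$-competitor for $(Q_b,s_b,V_b)$. Hence
$\tilde u\le v_b+\theta$ at $\pi(z^0)$. This proves
\begin{equation}\label{eq: caps}
u\le v+4\e\quad\text{on }Z .
\end{equation}

Now let $|c|=1$. Take $Y=\ol O\cap\{F=c\}$ and $Y'=Y\cap Z$, and let $q$ be the barrier
of Step 1. For $k$ large we have $|\rho|\le6\theta$ on $Y$. So Lemma
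\ref{lem: comparison} applies, and the oscillation of $q-v$ on $Y$ is at most
$12A\theta\le\e$. By \eqref{eq: V close 2} and \eqref{eq: caps} we get $u\le v+5\e$ on
$Y$. In view of \eqref{eq: boundary}, this completes the proof of Proposition
\ref{prop: main}.\qed

\section{Solutions on Stein manifolds}
In this section $X$ is Stein and (H1)--(H4) hold. A \emph{solution} is a smooth solution
of $\Fc(z,dd^cu)=0$. The function $\Fc$ is non-decreasing in $T$, it satisfies
$\Fc(z,T+t\omega)=\Fc(z,T)+t$, and $\Cc=\{\Fc>0\}$. We fix a smooth strictly
plurisubharmonic function $\f$ on $X$.

We will use the classical comparison principle. Let $u_1,u_2$ be continuous on a compact
set $Y$ and smooth in its interior, with $\Fc(z,dd^cu_1)\ge0\ge\Fc(z,dd^cu_2)$ there.
Then $u_1-u_2$ attains its maximum on $\partial Y$. Indeed, $u_1+t\f-u_2$ has no
interior maximum for $t>0$.

\subsection{Approximation across a cut}
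\begin{definition}
Let $L\subset X$ be compact. Let $B$ be an open set, relatively compact in a chart with
coordinates $z$, and put $x=\re z_1$. Let $s\in\R$ be such that $x<s$ on
$L\cap\partial B$. We say that the compact set
$$
L'=L\setminus(B\cap\{x>s\})
$$
is obtained from $L$ by a \emph{cut}.
\end{definition}

\begin{lemma}\label{lem: cut}
Let $L'$ be obtained from $L$ by a cut. Then every solution near $L'$ is a uniform limit
on $L'$ of solutions near $L$.
\end{lemma}
\begin{proof}
Let $u$ be a solution near $L'$, and write $B_t=B\cap\{x>s+t\}$. After shrinking its
domain, we may assume that $u$ is the restriction of a smooth function on $X$, also
denoted by $u$. Choose $t>0$ and a smoothly bounded open set $D\Subset X$ containing
$L$, such that $x<s$ on $\ol D\cap\partial B$ and $u$ is a solution near
$\ol D\setminus B_{3t}$. Let $0<\e<t$.

Let $h$ be a smooth convex function on $\R$ which vanishes on $(-\infty,0]$ and has
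$h'>0$ on $(0,+\infty)$. Choose $c>0$ with $c|z|^2<t$ on $\ol B$ and $c|\f|\le\e$ on
$\ol D$. Put $\Phi=h(x-s-2t+c|z|^2)$ in $B$, and $\Phi=0$ outside $B$. Near $\ol D$ this
function is smooth and plurisubharmonic. It vanishes outside $B_t$ and is strictly
plurisubharmonic in $B_{2t}$. So for $N$ large,
$$
v=u+c\f+N\Phi
$$
is a strict subsolution on $\ol D$, and $|v-u|\le\e$ on $\ol D\setminus B_t$.

Apply Proposition \ref{prop: main} to $v$ on $Q=\ol D\cap\ol B$. Since $x<s$ on
$Q\cap\partial B$, the function $V$ extends by $v$ to a strict subsolution on $\ol D$.
By (H4), applied to each component of $D$, there is a solution $u'\in C^\infty(\ol D)$
with $u'=V$ on $\partial D$. The comparison principle gives $u'\ge V$.

A point of $Q\cap\{x>s\}$ where $u'>V$ lies in $D\cap B$. Hence $u'$ is a
$\kappa$-competitor for $(Q,s,V)$, and $u'\le v+\e$ on $\ol U\setminus U$. The compact
set $Y=(\ol D\setminus B)\cup\ol U$ satisfies
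$$
L'\subset Y\subset\ol D\setminus B_t,\qquad
\partial Y\subset\partial D\cup(\ol U\setminus U).
$$
On $Y$ we have $|V-u|\le2\e$. It follows that $u'\ge u-2\e$ on $Y$ and $u'\le u+2\e$ on
$\partial Y$. Since $u$ is a solution near $Y$, the comparison principle gives
$|u'-u|\le2\e$ on $Y$.
\end{proof}

\subsection{Reduction by finitely many cuts}
\begin{lemma}\label{lem: chain}
Let $K\subset L$ be compact subsets of $X$, with $K$ holomorphically convex or empty.
Let $N$ be an open neighborhood of $K$. Then finitely many cuts transform $L$ into a set
$L'$ with $K\subset L'\subset N$.
\end{lemma}
\begin{proof}
Let $\Lc$ be the family of sets which contain $K$ and are obtained from $L$ by finitely
many cuts. The data of a cut of a compact set also define a cut of each of its compact
subsets. So $\Lc$ is stable under finite intersections. By compactness it suffices to
show that the intersection $L_\infty$ of all members of $\Lc$ is $K$.

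Suppose not. Since $K$ is holomorphically convex, there is a smooth strictly
plurisubharmonic function which is negative on $K$ and positive somewhere on $L_\infty$.
Take coordinates centered at a point where it attains its maximum on $L_\infty$. By
Taylor's formula there are a closed ball $\ol{B_0}$ around $0$ disjoint from $K$, a
constant $c>0$, and a holomorphic polynomial $P$ of degree at most two with $P(0)=0$,
such that
\begin{equation}\label{eq: peak}
\re P+2c|z|^2\le0\quad\text{on }L_\infty\cap\ol{B_0}.
\end{equation}
For small $a\in\C^n$, the function $h_a=\re(P+a\cdot z)+c|z|^2$ attains its maximum on
$L_\infty\cap\ol{B_0}$ at a point $z_a\in B_0$.

We claim that $dh_a(z_a)\ne0$ for some small $a$. Note that $z_0=0$, so this is clear if
$dP(0)\neq0$. Otherwise the map $z\mapsto dh_0(z)$ is real linear. If the claim fails,
this map is onto, hence invertible, and the points $z_a$ fill a neighborhood of $0$.
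Then \eqref{eq: peak} holds near $0$, which contradicts the mean value property of
$\re P$.

For such an $a$ we can write $h_a-h_a(z_a)=\re P_1+c|z-z_a|^2$, where $P_1$ is
holomorphic, $P_1(z_a)=0$ and $dP_1(z_a)\ne0$. Use $P_1$ as the first coordinate of a new
chart at $z_a$. Let $B=\{|z-z_a|<r\}$, with $r$ so small that $\ol B$ lies in $B_0$ and
in this chart. Put $s=-cr^2/2$. Then $\re P_1<s$ on $L_\infty\cap\partial B$. By
compactness the same holds on $L_1\cap\partial B$ for some $L_1\in\Lc$. The
corresponding cut of $L_1$ belongs to $\Lc$ and does not contain $z_a$. This contradicts
$z_a\in L_\infty$.
\end{proof}

\subsection{Convergence of derivatives}
We use the following case of Savin's small perturbation theorem \cite{Sa07}. Let
$\mathcal G(y,M)$ be a smooth function of a point $y$ in the closed unit ball of $\R^N$
and of a symmetric matrix $M$. Assume that $\mathcal G$ is non-decreasing in $M$,
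uniformly elliptic near $M=0$, and that $\mathcal G(y,0)=0$. Then for each small
$\delta>0$, every solution of $\mathcal G(y,D^2h)=0$ with $\sup|h|$ small enough has
$C^{2,1/2}$ norm at most $\delta$ in the ball of radius $1/2$.

\begin{lemma}\label{lem: Savin}
If solutions $u_j$ converge uniformly to a solution $u$ on an open set, then they
converge with all derivatives on its compact subsets.
\end{lemma}
\begin{proof}
The functions $h=u_j-u$ solve $\Fc(z,dd^cu+dd^ch)=0$. By (H3), Savin's theorem applies
to this equation in coordinate balls. Schauder estimates then bound all derivatives of
$u_j-u$ on compact sets, uniformly for large $j$. The lemma follows.
\end{proof}

\section{Proof of the main results}
\subsection{Proof of Theorem D}
Let $u$ be a solution near $K$. Choose holomorphically convex compact sets
$K_0\subset K_1\subset\cdots$ which exhaust $X$, each contained in the interior of the
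next, such that $K_0$ is a neighborhood of $K$ and $u$ is a solution near $K_1$. Put
$u_1=u$ and fix $\e>0$.

Suppose that $u_j$ is a solution near $K_j$. By Lemma \ref{lem: chain}, finitely many
cuts transform $K_{j+1}$ into a compact set which contains $K_j$ and lies in the domain
of $u_j$. We apply Lemma \ref{lem: cut} to these cuts in reverse order. This shows that
$u_j$ is a uniform limit on $K_j$ of solutions near $K_{j+1}$. By Lemma \ref{lem: Savin}
there is a solution $u_{j+1}$ near $K_{j+1}$ with
$$
\|u_{j+1}-u_j\|_{C^j(K_{j-1})}\le2^{-j}\e .
$$
The sequence $(u_j)$ converges with all derivatives to a solution on $X$, which differs
from $u$ by at most $\e$ on $K_0$. Letting $\e\to0$ and using Lemma \ref{lem: Savin}
again, we get the approximation statement.

For existence, run the same argument with $K=K_0=K_1=\emptyset$. The proofs of Lemmas
\ref{lem: cut} and \ref{lem: chain} allow $L'$ and $N$ to be empty.\qed

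\subsection{Proof of Theorems A and B}
For a real $(1,1)$-form $T$ on a Hermitian vector space, let $S_j(T)$ be the $j$-th
elementary symmetric function of its eigenvalues. The cone
$\Gamma_m=\{S_1>0,\dots,S_m>0\}$ is convex and stable under addition of semipositive
forms. Its closure is $\{S_1\ge0,\dots,S_m\ge0\}$. On $\Gamma_m$ the function
$S_m^{1/m}$ is concave and has positive definite derivative, and it vanishes on
$\partial\Gamma_m$; see \cite{Ga59,Bl05}. Put
$$
\Cc=\Big\{T:\ \chi+T\in\Gamma_m,\ S_m(\chi+T)>\binom nm f\Big\}.
$$
Then (H1) holds, and the solutions of $\Fc=0$ are the admissible solutions of
\eqref{eq: hessian}. Condition (H3) follows from the implicit function theorem.

If $\xi$ is a unit covector, then
$$
S_j(T+t\,i\xi\wedge\bar\xi)=S_j(T)+t\,S_{j-1}(T|_{\ker\xi}).
$$
Letting $t\to+\infty$, and using that restriction is an open map, we see that the
restrictions to $\ker\xi$ of the forms in $\Gamma_m\cap\{S_m>c\}$ are exactly the forms
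in $\Gamma_{m-1}$, for any $c\ge0$. After $m-1$ restrictions we reach
$\Gamma_1=\{S_1>0\}$ in dimension $n-m+1$. This is (H2), with $d=n-m+1$ and
$\alpha=\chi$.

Finally, Collins and Picard \cite{CP22} proved that on a compact Hermitian manifold with
non-empty smooth boundary, the Dirichlet problem for \eqref{eq: hessian} has a smooth
admissible solution whenever it has a smooth admissible subsolution with the given
boundary values. This is (H4). Both theorems now follow from Theorem D.\qed

\subsection{Proof of Corollary C}
We use the Baire category proof of Birkhoff's theorem on universal entire functions
\cite{Bi29}. The set $\mathcal S$ of smooth admissible entire solutions is closed in
$C^\infty(\C^n)$ and invariant under translations. It is non-empty, separable and
completely metrizable.

Let $O$ and $O'$ be non-empty open subsets of $\mathcal S$. The union of two disjoint
closed balls is polynomially convex. Applying Theorem A to two large balls far apart, we
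find an element of $O'$ which has a translate in $O$. Thus the elements of $\mathcal S$
with a translate in $O$ form a dense open set. Let $O$ run through a countable base. By
Baire's theorem some $u\in\mathcal S$ has translates dense in $\mathcal S$. By Theorem A
it has the required property.\qed

\medskip
We end with two other equations to which Theorem D applies.

\begin{examp}\label{ex: quotient}
Let $1\le l\le n-1$ and consider, on a Stein Hermitian manifold,
$$
(\chi+dd^cu)^n=f\,(\chi+dd^cu)^{n-l}\wedge\omega^l,\qquad\chi+dd^cu>0,
$$
with $f$ smooth and positive. The case $l=1$ is the $J$-equation. Let $\Cc$ be the set of
$T$ such that the eigenvalues $\lambda_j$ of $\chi+T$ are positive and
$$
S_l(1/\lambda_1,\dots,1/\lambda_n)<\binom nl f^{-1}.
$$
Conditions (H1) and (H3) follow from the concavity and ellipticity of
$(S_n/S_{n-l})^{1/l}$ on the positive cone. The infimum over $\Cc_z$ of the smallest
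$\lambda_j$ is $f/n$ if $l=1$, and $0$ if $l\ge2$. So (H2) holds with $d=1$, and with
$\alpha=\chi-f\omega/n$ or $\alpha=\chi$ respectively. Guan and Sun \cite{GS15} proved
that the Dirichlet problem for this equation on a compact Hermitian manifold with
boundary is smoothly solvable when there is an admissible subsolution. This is (H4).
\end{examp}

\begin{examp}\label{ex: phase}
Let $X\subset\C^n$ be a pseudoconvex domain and $\omega=\beta$. Consider the deformed
Hermitian Yang--Mills equation
$$
\sum_{j=1}^n\arctan\lambda_j(dd^cu)=h,\qquad(n-2)\frac\pi2<h<n\frac\pi2,
$$
with $h$ smooth. Put $\Cc=\{T:\sum_j\arctan\lambda_j(T)>h\}$. Its fibers are convex
\cite{Yu06,CPW17}, and (H1) and (H3) follow. Condition (H2) holds with $d=1$ and
$\alpha=-\tan\big(h-(n-1)\pi/2\big)\beta$. Collins, Picard and Wu \cite{CPW17} solved
the Dirichlet problem smoothly on any smoothly bounded domain of $\C^n$ which carries a
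subsolution. This is (H4). In particular, for constant $h$, every solution near a
polynomially convex compact set is a limit of entire solutions. The real equation, in
contrast, has only quadratic entire solutions \cite{Yu06}.
\end{examp}

\end{document}
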